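\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{claim}[theor]{Claim}
\newtheorem{definition}[theor]{Definition}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{rem}[theor]{Remark}

\def\Prob{{\mathbb P}}
\def\E{{\mathbb E}}
\def\Z{{\mathbb Z}}
\def\Fp{{\mathbb F}_p}
\def\V{{\mathbb V}}
\def\CC{{\mathcal C}}
\def\supp{{\rm supp}\,}
\def\rk{{\rm rk}\,}
\def\wt{{\rm wt}}
\def\eps{\varepsilon}
\def\ee{{\bf e}}

\title{The rank of randomly rewired regular graphs\\ of constant degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix $d\geq 3$ and take an arbitrary $d$-regular graph or digraph on $n$ vertices
which expands, has unique-neighbour expansion on small sets, and has few short cycles.
Cut a random $\eps$-fraction of its edges and join the loose ends at random.
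We show that, however small $\eps>0$ is, the resulting adjacency matrix is invertible
with probability tending to one. Moreover, at every large prime its cokernel has the
same limiting distribution as that of a Haar random $p$-adic matrix (symmetric in the
undirected case). The proof combines simple switchings with a delocalization theorem
modulo prime powers, which we derive from a Brascamp--Lieb inequality.
\end{abstract}

\noindent
{\small \bf AMS 2010 Classification:}
{\small primary: 60B20, 15B52, 05C80; secondary: 05C50, 60C05, 94A17}

\section{Introduction}

The study of invertibility of discrete random matrices began with Koml\'os \cite{Kom},
who treated independent $0/1$ entries. Among sparse matrices with dependent entries, the
basic example is the adjacency matrix of a uniformly random $d$-regular graph. Costello
and Vu \cite{CV} conjectured that it is non-singular with probability tending to one as
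soon as $d\geq3$. In the directed model this was proved by Cook \cite{Cook} for
$\min(d,n-d)\gg\ln^2n$, and by Litvak, Lytova, Tikhomirov, Tomczak-Jaegermann and Youssef
\cite{LLTTY1} for $d$ growing arbitrarily slowly. For a large constant $d$, the same five
authors showed in \cite{LLTTY2} that the rank is at least $n-1$. They proved that most
simple switchings raise the rank of a typical singular matrix, and observed that the missing step
is to show that few switchings make an invertible matrix singular.

The case of constant degree was then settled by another method. Huang \cite{Huang} and
M\'esz\'aros \cite{Mes} (see also Nguyen and Wood \cite{NW}) counted null vectors modulo
a prime, and \cite{Mes,NW} also found limiting laws for Sylow subgroups of cokernels.
Recently Lei \cite{Lei} obtained a full asymptotic expansion of the singularity probability
in the undirected model, and He and Huang \cite{HH} proved the oriented Kesten--McKay law
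in the directed one.

In all these works the whole graph is random, and the proofs of invertibility in constant degree rest on
exact formulas for the probability that a given vector lies in the kernel. In this paper
we ask how much of that randomness is needed. For dense matrices, it is a central fact of
smoothed analysis that a random perturbation of a fixed matrix is invertible \cite{TV},
and many entries may be left deterministic \cite{Cook2}. Cokernels of partially
random matrices were studied in \cite{KLY,Raj}. These results concern independent entries
and, to our knowledge, none of them covers matrices of bounded degree. We show that in
constant degree it is enough to randomize an arbitrarily small fraction of the edges.

We treat graphs and digraphs together. A $d$-regular digraph on $n$ vertices is identified
with the bipartite graph on $V=V_1\sqcup V_2$ whose two \emph{sides} are the rows and the
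columns of its adjacency matrix. For an undirected graph we put $V=V_1=V_2$, so there is
one side, which is opposite to itself. Loops and double edges are allowed and count as
cycles of length one and two. We write $M_\Gamma$ for the symmetric $V\times V$ adjacency
matrix of $\Gamma$, in which a loop contributes $2$. Its $V_1\times V_2$ block is the usual
$n\times n$ adjacency matrix. For a subset $X$ of a side, $N(X)$ is the set of vertices
adjacent to $X$, and $y$ is a \emph{unique neighbour} of $X$ if
$\sum_{x\in X}M_\Gamma(y,x)=1$.

\begin{definition}\label{def: host}
Let $\kappa>0$. A sequence $(\Gamma_n)$ of $d$-regular graphs or digraphs on $n$ vertices
is $\kappa$-pseudorandom if, for every subset $X$ of a side,
\begin{itemize}
\item[(i)] $|N(X)|\geq |X|+\kappa\min(|X|,n-|X|)$;
\item[(ii)] if $|X|\leq\kappa n$, then $X$ has at least $\kappa|X|$ unique neighbours;
\end{itemize}
and if (iii) for every fixed $\ell$ the number of cycles of length $\ell$ is at most $n^{o(1)}$.
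\end{definition}

Let $\Gamma$ have $E$ edges and put $K=\lceil\eps E\rceil$. The \emph{$\eps$-rewiring} of
$\Gamma$ is obtained by choosing $K$ edges uniformly at random, cutting each into two
half-edges, and joining these $2K$ half-edges by a uniformly random perfect matching. In
the directed case, half-edges on $V_1$ are matched with half-edges on $V_2$. The result is
again $d$-regular. For graphs, this is one step of the dynamic configuration model of
\cite{AGHH}. Our main result is the following.

\begin{theor}\label{th: main}
For every $d\geq3$ and $\kappa>0$ there is $\eps_0>0$ with the following property. Let
$0<\eps\leq\eps_0$, let $(\Gamma_n)$ be any $\kappa$-pseudorandom sequence of $d$-regular
graphs or digraphs, and let $A_n$ be the adjacency matrix of the $\eps$-rewiring of
$\Gamma_n$. Then
$$
\Prob\{\rk A_n=n\}\to1\qquad\mbox{as }n\to\infty.
$$
\end{theor}

We deduce it from a more precise statement. Below $\Z_p$ denotes the $p$-adic integers, and
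$b(\Lambda)$ is the number of symmetric perfect bilinear pairings
$\Lambda\times\Lambda\to{\mathbb C}^*$.

\begin{theor}\label{th: cok}
In the setting of Theorem~\ref{th: main} there is $p_0=p_0(d,\kappa,\eps)$ such that for
every prime $p\geq p_0$ and every finite abelian $p$-group $\Lambda$ the probability that
$\Z_p^n/A_n\Z_p^n\cong\Lambda$ converges to
$$
\frac{1}{|{\rm Aut}\,\Lambda|}\prod_{i\geq1}(1-p^{-i})
\qquad\mbox{or}\qquad
\frac{b(\Lambda)}{|\Lambda|\,|{\rm Aut}\,\Lambda|}\prod_{i\geq1}(1-p^{1-2i})
$$
in the directed and the undirected case respectively.
\end{theor}

These are the limits of the same probabilities for Haar random square matrices over $\Z_p$
\cite{FW} and for Haar random symmetric ones \cite{CKLPW}, as the size tends to infinity.

No assumption is made on the rank of the initial matrix, and all but $O(\eps n)$ of its rows
are left unchanged. By a diagonal argument, Theorem~\ref{th: main} also holds for some
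sequence $\eps_n\to0$, so $o(n)$ random edges suffice. If $\Gamma_n$ is simple, the theorem
remains true conditionally on the rewired graph being simple (Remark~\ref{r: simple}).

The configuration model is invariant under rewiring and, by standard estimates, satisfies
(i)--(iii) with high probability. Hence Theorem~\ref{th: main} contains the conjecture of
Costello and Vu in every constant degree. It does not follow from any bound for the uniform
model: the graphs within $K$ edges of $\Gamma_n$ form a superexponentially small fraction of
all regular graphs, whereas the singular ones form a polynomially small fraction. A condition
such as (ii) is necessary, since two equal columns survive the rewiring with probability
about $(1-\eps)^{2d}$.

Let us describe the proof. Among the rewired edges we mark a small linear number of
\emph{gadgets}. These are single vertices and single edges whose connections to the rest of
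the graph are uniformly random. The rest of the graph enters only through a linear code, formed
by the boundary values of the solutions of its equations. We show that this code satisfies the
dimension condition of a Brascamp--Lieb inequality. The resulting entropy inequality replaces
the exact counting formulas and gives a delocalization theorem (Theorem~\ref{th: deloc}): modulo
a power of $p$, vectors which satisfy all but a few equations are equidistributed on the
gadgets. This applies to the columns of the inverse as well as to null vectors, so it controls
switchings in both directions, as asked for in \cite{LLTTY2}. A random switching turns out to act
on the cokernel like the addition of uniformly random rows and columns, and stationarity
identifies the limit.

Several ingredients come from earlier work. Comparing the entropy of a star with that of an
edge is the method of Backhausz and Szegedy \cite{BS}, and related estimates underlie
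\cite{Huang,Mes,Lei}. In the uniform model, Lei \cite{Lei} also studies the code of boundary
values of a graph with erased edges, and uses a propagation argument like our
Lemma~\ref{l: stop}. He and Huang \cite{HH} reverse a transposition by means of finite field
information on the inverse. The new point here is a bound on the number of solutions in the
deterministic part of the graph which is accurate enough to drive such arguments.

\section{Preliminaries}

We write $\ee_v$ for the coordinate vectors, $\supp x$ for the support of a vector,
$t_+=\max(t,0)$, and $H$ and $I$ for Shannon entropy and mutual information. The letters
$C,c$ denote positive constants depending only on $d$ and $\kappa$. ``With high probability''
(w.h.p.) means with probability tending to one as $n\to\infty$, all other parameters being
fixed. For a matrix $D$, let $\nu(D)$ be the largest number of non-zero entries of $D$ with no
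two in one row or column.

The first lemma is a variant of L\"uck's approximation argument \cite{Luck}; compare \cite{BLS}.

\begin{lemma}\label{l: rank}
For every $\delta>0$ there is $p_1=p_1(d,\delta)$ with the following property. Let $\Sigma_n$
be graphs with at most $2n$ vertices, degrees at most $d$, and $o(n)$ cycles of each fixed
length. Then for all large $n$ and all primes $p\geq p_1$, every submatrix $D$ of
$M_{\Sigma_n}$ has rank at least $\nu(D)-\delta n$ over $\Fp$.
\end{lemma}

\begin{proof}
We may assume that $D$ is square of order $\nu(D)\leq2n$. Multiply its entries by independent
random signs. The mean square of the determinant is the permanent of $(D_{ij}^2)$, which is at
least one. So some signing $\tilde D$ has $|\det\tilde D|\geq1$. Since $\|\tilde D\|\leq d$, at
most $2n\ln d/\ln(1/t)$ of its singular values are smaller than $t\in(0,1)$.

Put $f(y)=(1-y/d^2)^\ell$. A closed walk in a tree uses each edge an even number of times.
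Hence $f(D^TD)$ and $f(\tilde D^T\tilde D)$ have the same diagonal entry at every vertex whose
$\ell$-neighbourhood is a tree. Thus, over the reals,
$$
\dim\ker D\leq{\rm tr}\,f(D^TD)\leq\frac{2n\ln d}{\ln(1/t)}+2n(1-t^2/d^2)^\ell+o(n).
$$
This is at most $\delta n/2$ if $t$ is small and $\ell$ is large. So $D$ has an invertible
submatrix of order at least $\nu(D)-\delta n/2$. Its determinant is at most $d^{2n}$ in
absolute value and is divisible by $p^k$, where $k$ is its corank modulo $p$. Therefore
$k\leq2n\ln d/\ln p\leq\delta n/2$ for large $p$.
\end{proof}

In particular, if $\Sigma_n$ is regular, then $\dim\ker M_{\Sigma_n}\leq\delta n$ over $\Fp$ by
Hall's theorem. The next lemma says that a solution with large support cannot avoid a random
set of edges.

\begin{lemma}\label{l: sample}
For every $\alpha\in(0,1)$ there is $\vartheta=\vartheta(\alpha)\in(0,\alpha)$ with the following
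property. Let ${\mathcal E}$ be a set of edges of a graph $\Sigma$, and let ${\mathcal S}$ be a
uniformly random subset of ${\mathcal E}$ of size $m\leq\alpha|{\mathcal E}|/2$. Assume that
$\dim\ker M_\Sigma\leq\vartheta m$ over $\Fp$. Then the following holds with probability at least
$1-e^{-\alpha m/64}$. If ${\mathcal A}\subset{\mathcal S}$ has at most $\vartheta m$ elements, an
$\Fp$-valued vector $x$ vanishes at the endpoints of the edges of
${\mathcal S}\setminus{\mathcal A}$, and $M_\Sigma x$ is supported on the endpoints of the edges of
${\mathcal A}$, then $\supp x$ meets fewer than $\alpha|{\mathcal E}|$ edges of ${\mathcal E}$.
\end{lemma}

\begin{proof}
Order ${\mathcal S}$ at random, fix the positions occupied by ${\mathcal A}$, and reveal these
edges. The vectors $x$ for which $M_\Sigma x$ is supported on their endpoints form a space of
dimension at most $3\vartheta m$. Reveal the other edges one at a time, each time passing to the
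subspace of vectors vanishing at both endpoints. As long as the current space contains a vector
whose support meets $\alpha|{\mathcal E}|$ edges, the next edge lowers the dimension with
probability at least $\alpha/2$. There are at least $m/2$ steps. For $\vartheta\leq\alpha/24$,
Chernoff's bound shows that such a vector survives with probability at most $e^{-\alpha m/32}$.
The number of choices of the positions is at most $(e/\vartheta)^{\vartheta m}\leq e^{\alpha m/64}$
if $\vartheta$ is small.
\end{proof}

\begin{claim}\label{c: sum}
Let $Y,Y'$ be independent random elements of a finite abelian group with
$H(Y+Y')=H(Y)=H(Y')$. Then $Y$ and $Y'$ are uniform on cosets of one subgroup.
\end{claim}

\begin{proof}
Since $H(Y+Y')=H(Y+Y'\,|\,Y')$, the sum is independent of $Y'$. So the law of $Y$ is invariant
under the subgroup generated by the differences of values of $Y'$. The same holds with $Y$ and
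$Y'$ interchanged, and the claim follows.
\end{proof}

The last lemma is the entropy form of the Brascamp--Lieb inequality for finite groups, due to
Christ \cite{Christ}. We include a proof by the doubling argument of Geng and Nair \cite{GN}.

\begin{lemma}\label{l: BL}
Let $\phi_j$ be finitely many linear maps on a finite-dimensional space $\CC$ over $\Fp$, and let
$w_j\geq0$. If $\dim U\leq\sum_jw_j\dim\phi_j(U)$ for every subspace $U\subset\CC$, then
$H(Z)\leq\sum_jw_jH(\phi_jZ)$ for every random element $Z$ of $\CC$.
\end{lemma}

\begin{proof}
Among the maximizers of $\Phi(Z)=H(Z)-\sum_jw_jH(\phi_jZ)$ choose one of largest entropy. Let
$Z'$ be an independent copy and $Y=Z+Z'$. Then $2H(Z)=H(Y)+H(Z|Y)$ and
$2H(\phi_jZ)\geq H(\phi_jY)+H(\phi_jZ|Y)$. So $2\Phi(Z)$ is at most $\Phi(Y)$ plus the average of
$\Phi$ over the conditional laws of $Z$ given $Y$. Hence $Y$ is also a maximizer, and therefore
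$H(Y)=H(Z)$. By Claim~\ref{c: sum}, $Z$ is uniform on a coset of a subspace, and then
$\Phi(Z)\leq0$ by assumption.
\end{proof}

\section{Structure of the rewired graph}

From now on $\Gamma=\Gamma_n$ is as in Theorem~\ref{th: main}, $\Gamma'$ is its $\eps$-rewiring,
$M=M_{\Gamma'}$, and $F$ is the set of the $2K$ cut half-edges. Edges of the random matching are
called \emph{new}. We write $\Gamma[T]$ for the subgraph induced on $T$.

Any $j$ disjoint pairs of half-edges involve at least $j$ edges of $\Gamma$. These are all cut with
probability at most $(K)_j/(E)_j$, where $(\cdot)_j$ is the falling factorial. The pairs are then
matched with probability at most $1/(K)_j$. Since $E\geq3n/2$,
\begin{equation}\label{eq: spread}
\Prob\{\mbox{$j$ given pairs are new edges}\}\leq1/(E)_j\leq(2/n)^j.
\end{equation}

Next, fix $F$ and suppose that at least $K$ of its half-edges are matched uniformly at random.
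There are $O(n^j)$ potential cycles of a given length with $j\geq1$ new edges, and each appears with
probability $O(n^{-j})$. So w.h.p.\ the resulting graph has $o(n)$ cycles of each fixed length. In
particular, Lemma~\ref{l: rank} applies to $\Gamma'$.

\begin{rem}\label{r: simple}
If $\Gamma$ is simple, then a new loop, or a new edge parallel to an uncut one, uses two cut edges,
and two parallel new edges use at least three. The same computation shows that the expected number
of loops and double edges in $\Gamma'$ is $O(\eps)$. So for small $\eps_0$ the graph $\Gamma'$ is
simple with probability at least $1/2$, and we may condition on this in Theorem~\ref{th: main}.
\end{rem}

\begin{lemma}\label{l: expand}
There is $\gamma=\gamma(d,\kappa)>0$ such that, if $\eps_0$ is small, then w.h.p.\ every subset $X$
of a side has the following properties in $\Gamma'$.
\begin{itemize}
\item[(a)] If $|X|\leq\gamma n$, then $X$ has at least $\gamma|X|$ unique neighbours.
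\item[(b)] If $\gamma n\leq|X|\leq n/2$, then $|N(X)|\geq|X|+\kappa\gamma n/2$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (b) follows from (i) as soon as $2K\leq\kappa\gamma n/2$. For (a), put $\beta=\kappa/(48d)$ and
let $c(T)$ be the number of components of $\Gamma[T]$ which are trees. We first show that for some
$\gamma_1=\gamma_1(d,\kappa)>0$, w.h.p.
\begin{equation}\label{eq: sparse}
\mbox{every $T$ with $|T|\leq\gamma_1n$ spans at most $c(T)+\beta|T|$ new edges.}
\end{equation}

We count the sets with $|T|=t$ and $c(T)=k$. Given a root in each component, there are at most $C^t$
such sets. At most $k+\beta t/4$ components are trees or have more than $4/\beta$ vertices, and their
roots can be chosen in at most $C^t(n/t)^{k+\beta t/4}$ ways. Each remaining component can be rooted
at one of the $m\leq n^{o(1)}$ vertices lying on cycles of length at most $4/\beta$. For large $n$
these roots can be chosen in at most $\min(2^m,(m+1)^t)\leq2^t(n/t)^{\beta t/4}$ ways. By
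\eqref{eq: spread}, a given $T$ spans at least $j$ new edges with probability at most
$2^{dt}(2dt/n)^j$, where we may assume $j\leq dt$. Hence \eqref{eq: sparse} fails with probability at
most $\sum_{1\leq t\leq\gamma_1n}C^t(t/n)^{\beta t/2}$, which is $o(1)$ for small $\gamma_1$.

Assume \eqref{eq: sparse}, put $\gamma=\min(\kappa/12,\gamma_1/(2d))$, and let $|X|\leq\gamma n$. In
the rest of the proof $N(X)$ refers to $\Gamma$. Put $T_0=X\cup N(X)$. Let $Y$ be the set of vertices
outside $T_0$ joined to $X$ by at least two edges of $\Gamma'$, and let $T=T_0\cup Y$. Then
$|T|\leq2d|X|$ and $c(T)\leq c(T_0)+|Y|$.

For a unique neighbour $y$ of $X$ in $\Gamma$, let $h_y$ be the half-edge at $X$ of the edge leading
to $y$. Call $y$ \emph{lost} if in $\Gamma'$ the half-edge $h_y$ does not lead to a unique neighbour of
$X$. Let $z$ be the number of those $y$ which are not lost. Then $X$ has at least $z$ unique neighbours
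in $\Gamma'$.

If $y$ is lost, then either $h_y$ belongs to a new edge inside $T$, or $y$ is joined to $X$ by a new
edge. Charge $y$ to $h_y$ in the first case, and to the half-edge at $y$ of that new edge in the second.
The charged half-edge lies in the same component of $\Gamma[T_0]$ as $y$. A half-edge is charged at most
twice, and twice only if its vertex is in $X\cap N(X)$.

For a component $D$ of $\Gamma[T_0]$, let $w_D$ be the number of unique neighbours of $X$ in $D$ (in the
graph $\Gamma$), divided by two if $D$ meets $X\cap N(X)$. By (ii), $\sum_Dw_D\geq\kappa|X|/2$. If $D$ is
a tree, then $w_D\geq3$. Indeed, if $X'\neq\emptyset$ is the part of $X$ in one class of the bipartition
of $D$, then $d|X'|\leq|X'|+|N(X')|-1$. So the other class contains at least
$2|N(X')|-d|X'|\geq(d-2)|X'|+2\geq3$ unique neighbours. If $D$ meets $X\cap N(X)$, this applies to both
classes. Combining the two bounds, $\sum_Dw_D\geq2c(T_0)+\kappa|X|/6$.

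Counting half-edges of the new edges inside $T$ and using \eqref{eq: sparse}, we get
$$
2c(T_0)+\kappa|X|/6-z+2|Y|\leq2c(T_0)+2|Y|+4\beta d|X|.
$$
Thus $z\geq\kappa|X|/12$.
\end{proof}

We now fix the remaining parameters. Let $L>4/\gamma$ be an even integer, and put
$$
\alpha_1=\gamma/4,\quad\theta_1=\vartheta(\alpha_1),\quad\alpha_2=\theta_1/(3d),\quad
\theta_2=\vartheta(\alpha_2),\quad\theta=\theta_2/4.
$$
We take $\eps_0$ so small that also $K\leq\alpha_1E/2$. Given $\eps$, let $\rho>0$ be sufficiently small
in terms of $d,\kappa,\eps$. Put $r=2\lfloor\rho n\rfloor$ and $\delta=\theta\rho/(8d)$. Finally, fix a
prime $p\geq p_0:=\max(p_1(d,\delta),d+1)$.

By Chebyshev's inequality, w.h.p.\ each side has at least $\eps^dn/2$ vertices all of whose half-edges lie
in $F$. Let $R$ consist of $r$ such vertices on each side, chosen by a rule depending only on $F$. A
\emph{stub} is a half-edge outside $R$ which is matched in $\Gamma'$ to a half-edge at $R$. Let $S_0$ be the
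set of stubs. A stub is \emph{isolated} if the ball of radius $2L$ around its vertex in $\Gamma'-R$ is a tree
and carries no other stub.

\begin{definition}
A gadget is a component of $\Gamma'[R]$ such that all edges leaving it end at isolated stubs, and which
consists either of one vertex and no edge (a single gadget), or of two vertices and one edge (a double gadget).
\end{definition}

In the directed case we discard the single gadgets with the largest labels on one side, so that both sides
have equally many. The edge of a double gadget is called \emph{inner}, and the other half-edges of gadgets are
called \emph{outer}. We orient each inner edge from a \emph{tail} in $V_1$ to a \emph{head} in $V_2$, using a fair
coin in the undirected case.

Let $Q$ be the set of vertices of the gadgets, let $B=\Gamma'-Q$, and let $S\subset S_0$ be the set of stubs
attached to gadgets. These stubs sit at distinct vertices, and we identify them with their vertices. The numbers
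$|Q\cap V_i|$ and $s:=|S\cap V_i|$ do not depend on the side.

Let ${\mathcal D}$ denote the following data: $F$, the graph $B$, the single gadgets, and the sets of tail and
head half-edges. Given ${\mathcal D}$, the graph $\Gamma'$ is determined by a bijection $\sigma$ from tails to
heads and a bijection $\pi$ from outer half-edges to $S$ which joins opposite sides. Every choice of $\sigma$ and
$\pi$ leads to the same data. Therefore
\begin{equation}\label{eq: uniform}
\mbox{given ${\mathcal D}$, the bijections $\sigma$ and $\pi$ are independent and uniform.}
\end{equation}

\begin{lemma}\label{l: gadgets}
W.h.p.\ each side has at least $(1-C\rho/\eps)r$ single gadgets, and there are at least $c\rho r/\eps$ double
gadgets. In particular, $r\leq s\leq dr$ and $|S_0\setminus S|\leq C\rho r/\eps$.
\end{lemma}

\begin{proof}
Fix $F$ and explore the ball of radius $2L+3$ in $\Gamma'$ around a random vertex $u\in R$ of a given side. It has
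bounded size and is a tree with probability $1-o(1)$. Each new edge that we reveal ends in $R$ with conditional
probability between $c\rho/\eps$ and $C\rho/\eps$. If the ball is a tree containing no other vertex of $R$, then
$u$ is a single gadget. This has probability at least $1-C\rho/\eps$. If it is a tree containing exactly one other
vertex of $R$, adjacent to $u$, then $u$ lies in a double gadget. This has probability at least $c\rho/\eps$.
Exchanging the ends of two new edges changes the number of such vertices $u$ by $O(1)$. So these numbers are within
$o(n)$ of their means w.h.p., by Azuma's inequality for random matchings (see \cite[Theorem~2.19]{Wor}).
\end{proof}

\begin{lemma}\label{l: stop}
W.h.p.\ every non-empty $X\subset V_i\setminus Q$ with $|X|\leq\gamma n$ has a unique neighbour in $\Gamma'$ lying
outside $Q\cup S$.
\end{lemma}

\begin{proof}
Suppose that $X$ has none. Let $S_X$ be the set of stubs $a\in S$ within distance one of $X$ in $B$. Then $X$ has at
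most $2|S_X|$ unique neighbours, so $\gamma|X|\leq2|S_X|$ by Lemma~\ref{l: expand}.

For $a\in S_X$, consider the ball of radius $L$ around $a$ in $\Gamma'-R$ as a tree rooted at $a$. It has a vertex of
$X$ at depth at most one. A child of this vertex is not a unique neighbour, so it has a child in $X$. Repeating, we
find $L/2$ vertices of $X$ in the ball. These balls are disjoint, whence $|S_X|\leq2|X|/L$. This contradicts
$L>4/\gamma$.
\end{proof}

\section{Delocalization modulo prime powers}

For an abelian group $\V$ define
$$
\CC(\V)=\{x\in\V^{V\setminus Q}:\ \supp(M_Bx)\subset S\},
$$
and let $\CC_i$ be the space of vectors of $\CC(\Fp)$ supported on $V_i$. For $a\in S$ put
$$
t_a(x)=-(M_Bx)(a),\qquad\phi_a(x)=(t_a(x),x(a)).
$$
Thus $t_a(x)$ is the value which the gadget vertex attached to $a$ must take for the equation at $a$ to hold. The
\emph{weight} of $x$ is $\wt(x)=|\supp(M_Bx)|+|S\cap\supp x|$. All these objects depend only on ${\mathcal D}$.

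\begin{lemma}\label{l: weight}
W.h.p.\ every non-zero $x\in\CC_i$ has $\wt(x)>\theta s$.
\end{lemma}

\begin{proof}
Delete $R$ from $\Gamma'$ and join the stubs of $S_0$ by an auxiliary uniform matching between opposite sides. We
obtain a $d$-regular graph $\Sigma$ on $V\setminus R$. Let ${\mathcal E}$ be the set of its edges formed from
half-edges of $F$, and let ${\mathcal S}\subset{\mathcal E}$ be the set of auxiliary edges. Condition on $F$ and on the
edges inside $R$. By symmetry, ${\mathcal E}$ is a uniform matching of the half-edges of $F$ outside $R$, and
${\mathcal S}$ is a uniform subset of ${\mathcal E}$ of size $m=|S_0|/2$. Here $r/2\leq s/2\leq m\leq dr$ w.h.p.

By Lemma~\ref{l: rank}, w.h.p.\ the kernels of $M_\Sigma$ and $M_\Gamma$ have dimension at most $\delta n$. Since
$\rho$ is small, Lemma~\ref{l: sample} applies to $(\Sigma,{\mathcal E},{\mathcal S})$ with $\alpha_2$. It also applies,
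with $\alpha_1$, to $\Gamma$, the set of all its edges, and the set of cut edges. Assume both conclusions.

Suppose that $x\in\CC_i$ is non-zero and $\wt(x)\leq\theta s$. By Lemma~\ref{l: stop}, $|\supp x|>\gamma n$. Let $x'$
agree with $x$ outside $R$ and vanish on $R$. Let ${\mathcal A}$ consist of the auxiliary edges containing a stub of
$S_0\setminus S$ or a stub $a\in S$ with $\phi_a(x)\neq0$. Then
$$
|{\mathcal A}|\leq\theta s+|S_0\setminus S|\leq\theta_2m.
$$
The vector $x'$ vanishes at the endpoints of the other auxiliary edges, and $M_\Sigma x'$ is supported on the endpoints
of ${\mathcal A}$. Hence $\supp x'$ meets fewer than $\alpha_2K$ edges of ${\mathcal E}$.

Let $W$ consist of the endpoints of these edges, the endpoints of ${\mathcal A}$, and $R$. Then $|W|\leq3\alpha_2K$, and
every vertex of $W$ carries a half-edge of $F$. Let ${\mathcal A}'$ be the set of cut edges of $\Gamma$ meeting $W$, so
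that $|{\mathcal A}'|\leq\theta_1K$. A vertex of $\supp x'$ carrying a half-edge of $F$ lies in $W$. So $x'$ vanishes at
the endpoints of the cut edges outside ${\mathcal A}'$.

If a vertex $w$ is not an endpoint of ${\mathcal A}'$, then $w\notin W$. Neither the cut edges at $w$ nor the edges of
${\mathcal E}$ at $w$ meet $\supp x'$, and so $(M_\Gamma x')(w)=(M_\Sigma x')(w)=0$. We conclude that $\supp x'$ meets fewer
than $\alpha_1E\leq\gamma dn/4$ edges of $\Gamma$. This is impossible, because $|\supp x'|\geq\gamma n/2$.
\end{proof}

\begin{lemma}\label{l: mds}
W.h.p., for all $I\subset S\cap V_{3-i}$ and $J\subset S\cap V_i$,
$$
\dim\{x\in\CC_i:\ \supp(M_Bx)\subset I,\ x|_J=0\}\leq(|I|-|J|)_++\delta n.
$$
\end{lemma}

\begin{proof}
The space is the kernel of the submatrix $D$ of $M$ with rows $V_{3-i}\setminus(Q\cup I)$ and columns
$V_i\setminus(Q\cup J)$. The number of columns minus the number of rows is $|I|-|J|$. By Lemma~\ref{l: rank}, it is enough
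to show that $\nu(D)$ equals the smaller dimension of $D$. By K\"onig's theorem, we must check that if $X$ and $Y$ index a
zero block of $D$, then $|X|+|Y|$ does not exceed the larger dimension.

The roles of rows and columns are symmetric, so assume that $|X|\leq|Y|$ and that $X$ is a set of columns. If
$|X|\leq\gamma n$, apply Lemma~\ref{l: stop} repeatedly, each time removing from $X$ the vertex adjacent to the unique
neighbour. This gives $|X|$ distinct neighbours outside $Q\cup S$. They index rows of $D$ not in $Y$, as required.
Otherwise $\gamma n<|X|\leq n/2$, since $|X|+|Y|\leq|N(X)|+|Y|\leq n$. Lemma~\ref{l: expand}(b) then gives
$|X|+|Y|\leq n-\kappa\gamma n/2\leq n-r-s$.
\end{proof}

The error term $\delta n$ is too large to be carried into an entropy estimate, where it would be multiplied by $\ln p$. The
following inequality has no error term.

\begin{lemma}\label{l: entropy}
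W.h.p., for every finite abelian $p$-group $\V$ and every random element $Z$ of $\CC(\V)$,
\begin{equation}\label{eq: entropy}
H(Z)\leq\sum_{a\in S}\Big(\frac1d\,H(\phi_aZ)+\frac{d-2}d\,H(t_aZ)\Big).
\end{equation}
\end{lemma}

\begin{proof}
Assume the conclusions of Lemmas~\ref{l: gadgets}, \ref{l: weight} and \ref{l: mds}. We first treat $Z\in\CC_i$ by verifying
the condition of Lemma~\ref{l: BL}. Given a subspace $U\subset\CC_i$, put
$$
I=\{a\in S:\ t_a|_U\neq0\},\qquad J=\{a\in S\cap V_i:\ x(a)=0\mbox{ for all }x\in U\}.
$$
Let $P$ be the set of $a\in(I\cap V_i)\setminus J$ with $\dim\phi_a(U)=1$. It is empty in the directed case. For $a\in P$ we have
$t_a(x)=\lambda_ax(a)$ on $U$ for some scalar $\lambda_a$. Write $k=|I|$, $l=|J|$, $m=|P|$, and note that $m\leq\min(k,s-l)$. We must
show that
$$
\dim U\leq w:=\frac{(d-1)k+s-l-m}{d}.
$$
Observe that
\begin{equation}\label{eq: slack}
w-(k-l-m)=\frac{s-k+(d-1)(l+m)}d\geq0.
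\end{equation}

\emph{Case 1: $k+s-l\leq\theta s$.} Then $U=\{0\}$ by Lemma~\ref{l: weight}.

\emph{Case 2: $s-k+l+m\leq\theta s/2$.} The vectors of $U$ satisfy the equations $(M_Bx)(v)=0$ for $v\in V_{3-i}\setminus(Q\cup I)$,
the equations $(M_Bx)(a)+\lambda_ax(a)=0$ for $a\in P$, and the equations $x(a)=0$ for $a\in J$. We claim that these are linearly
independent. In a vanishing linear combination, the coefficients of the first two groups form a vector $z$ on $V_{3-i}\setminus Q$.
It vanishes on $I\setminus P$, and $M_Bz$ is supported on $J\cup P$. So $z\in\CC_{3-i}$ and $\wt(z)\leq s-k+l+2m\leq\theta s$. Hence
$z=0$, and then the remaining coefficients vanish as well. Thus $\dim U\leq k-l-m\leq w$.

\emph{Case 3: neither of the above holds.} Choose $j\leq m$ stubs in $P$ and require $x$ to vanish at them. Then $t_a(x)$ also vanishes
at these stubs. Lemma~\ref{l: mds} gives
$$
\dim U\leq j+(k-l-2j)_++\delta n.
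$$
If $k-l\geq2m$, take $j=m$. By \eqref{eq: slack}, $\dim U\leq w-\theta s/(2d)+\delta n\leq w$. Otherwise take $j=\lceil(k-l)_+/2\rceil$,
which gives $\dim U\leq k/2+1+\delta n$. Since $d\geq3$ and $s-l-m\geq(s-l-k)/4$,
$$
w-\frac k2\geq\frac{k/2+s-l-m}{d}\geq\frac{k+s-l}{4d}\geq\frac{\theta s}{4d}\geq1+\delta n.
$$
This proves \eqref{eq: entropy} for $Z\in\CC_i$, and hence for $Z$ in a coset of $\CC_i$.

For general $Z$, fix a composition series of $\V$. Let $Z_0=0,Z_1,\ldots,Z_N=Z$ be obtained by reducing the values of $Z$ modulo terms of
this series, where each step refines the reduction by one factor on one side. Given $Z_{j-1}$, the vector $Z_j$ lies in a coset of a copy of
some $\CC_i$. So \eqref{eq: entropy} holds for $Z_j$ conditionally on $Z_{j-1}$. Now use
$H(\phi_aZ_j|Z_{j-1})\leq H(\phi_aZ_j|\phi_aZ_{j-1})$ and its analogue for $t_a$, and sum over $j$ by the chain rule.
\end{proof}

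We can now prove the delocalization theorem. For a power $q$ of $p$ put $\chi(t)=\exp(2\pi\sqrt{-1}\,t/q)$. We write $\E_{uv}$ for the average
over inner edges with tail $u$ and head $v$.

\begin{theor}\label{th: deloc}
Fix a power $q$ of $p$, an integer $k_0\geq0$ and $\eta>0$. W.h.p.\ the following holds for all $x,x'\in(\Z/q)^V$ such that $Mx$ and $Mx'$ are
supported on a set of at most $k_0$ vertices of $Q$. Unless $x|_{V_1}=0$ and $x'|_{V_2}=0$,
$$
\big|\E_{uv}\,\chi(x(u)+x'(v))\big|\leq\eta.
$$
\end{theor}

\begin{proof}
We may assume $\eta<\theta/2$. Condition on $\sigma$ and on data ${\mathcal D}$ for which Lemmas~\ref{l: gadgets}, \ref{l: weight} and
\ref{l: entropy} hold. By \eqref{eq: uniform}, $\pi$ is still uniform. Regard $\xi=(x,x')$ as a vector with values in $\V=(\Z/q)^2$.

\emph{Counting.} The restriction of $\xi$ to $B$ lies in $\CC(\V)$. The \emph{labelling} of a gadget is the list of the values of $\xi$ at its
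vertices and at the far ends of its outer half-edges. A labelling is \emph{valid} if the values at the $d$ neighbours of each gadget vertex sum to
zero. All but at most $k_0$ labellings are valid. An outer half-edge $h$ carries the pair $(X,Y)$ of values at its own vertex and at its far end. The
equation at $\pi(h)$ says that this pair equals $\phi_{\pi(h)}(\xi|_B)$.

The gadgets fall into \emph{kinds}: double gadgets, and single gadgets on each side. Let $m_\tau$ be the number of gadgets of kind $\tau$, and let
$\mu_\tau$ be the empirical law of their labellings. Let $\nu_i$ be the empirical law of $(X,Y)$ over the $s$ outer half-edges on $V_i$. It is a
weighted average of marginals of the laws $\mu_\tau$. For the law of a pair $(X,Y)$ put
$$
\psi(X,Y)=\frac1dH(X)+\frac{d-1}dH(Y|X),
$$
so that $H(X,Y)-\psi(X,Y)=\frac1dH(X,Y)+\frac{d-2}dH(X)$. Below, sums over $i$ run over the sides and have one term in the undirected case.

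Fix the laws $\mu_\tau$, for which there are $n^{O(1)}$ choices. There are at most $\exp\sum_\tau m_\tau H(\mu_\tau)$ ways to label all the gadgets.
Apply \eqref{eq: entropy} to a uniform element of the set of vectors of $\CC(\V)$ whose symbols $\phi_a$, $a\in S\cap V_{3-i}$, have empirical law
$\nu_i$ for each $i$. By concavity of entropy, this set has at most $\exp\big(s\sum_i(H(\nu_i)-\psi(\nu_i))\big)$ elements. Given the labellings and
such a vector, the probability that $\pi$ matches equal pairs is a product of inverse multinomial coefficients, and is at most
$n^{O(1)}\exp(-s\sum_iH(\nu_i))$. So the expected number of vectors $\xi$ with the given laws is at most $n^{O(1)}e^{n\Psi}$, where
$$
\Psi=\sum_\tau\frac{m_\tau}n\,H(\mu_\tau)-\frac sn\sum_i\psi(\nu_i).
$$

\emph{The exponent is not positive.} Suppose that all $\mu_\tau$ are supported on valid labellings. Let $X$ be the value at a gadget vertex and
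$Y_1,\ldots,Y_d$ the values at its neighbours. Any $d-1$ of the $Y_j$ determine the last one. Averaging over the omitted index gives
\begin{equation}\label{eq: star}
H(X,Y_1,\ldots,Y_d)\leq\sum_{j=1}^d\psi(X,Y_j).
\end{equation}
For a double gadget with vertex values $X_u,X_v$, submodularity bounds the entropy of the labelling by the sum of the entropies of the two stars minus
$H(X_u,X_v)$. Also
$$
\psi(X_u,X_v)+\psi(X_v,X_u)-H(X_u,X_v)=-\frac{d-2}d\,I(X_u;X_v).
$$
So for every kind, $H(\mu_\tau)$ is at most the sum of $\psi$ over the outer half-edges. As $\psi$ is concave, $\Psi\leq0$.

\emph{The case of equality.} Suppose that $\Psi=0$ and all $m_\tau/n$ are positive. Then $X_u$ and $X_v$ are independent, and \eqref{eq: star} is an
equality at every gadget vertex. Moreover, every outer half-edge on $V_i$ has marginal law $\nu_i$, because equality in the concavity of $\psi$ forces the
same law of $X$ and the same conditional laws of $Y$.

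Equality in \eqref{eq: star} means that, given $X=y$, any $d-1$ of the $Y_j$ are independent. For distinct $j,k,l$ we then have, conditionally,
$H(Y_l)\geq H(Y_j+Y_k)\geq H(Y_j)$. So all these entropies are equal. By Claim~\ref{c: sum}, the $Y_j$ are conditionally uniform on cosets of one subgroup
$U^y$.

In a single gadget on $V_i$ the $d$ variables $Y_j$ have the same conditional law and sum to zero. Since $p>d$, their common coset is $U^y$ itself. This
describes the conditional laws of $\nu_i$. In a double gadget, given $X_u=y$, the value $X_v$ is minus the sum of $d-1$ independent variables uniform on
$U^y$, and so it is uniform on $U^y$. As $X_v$ is independent of $X_u$, this subgroup does not depend on $y$. The same argument applies at the head. Thus there
are subgroups $U_1,U_2$ of $\V$, equal in the undirected case, such that
\begin{equation}\label{eq: equality}
\mbox{$(X_u,X_v)$ is uniform on $U_1\times U_2$, \ and $\nu_i$ is uniform on $U_i\times U_{3-i}$.}
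\end{equation}

\emph{Conclusion.} The function $\Psi$ is continuous, the ratios $m_\tau/n$ stay in a compact subset of $(0,1]$, and invalid labellings have mass $O(1/n)$. By
compactness and Markov's inequality, w.h.p.\ for every $\xi$ there are $U_1,U_2$ such that the empirical laws are within $\eta$, in the $\ell_1$ norm, of those in
\eqref{eq: equality}.

If the first coordinate is not identically zero on $U_1$, or the second is not identically zero on $U_2$, then the character in the theorem has mean zero on
$U_1\times U_2$, and we are done. Otherwise the restriction of $x$ to $V_1\setminus Q$ is an element of $\CC(\Z/q)$ of weight at most $2\eta s<\theta s$. If it were
non-zero, then a multiple of it would be non-zero with values in $(q/p)\Z/q\Z\cong\Fp$, contrary to Lemma~\ref{l: weight}. So it vanishes. Then $x$ also vanishes on
$Q\cap V_1$, where its values are of the form $t_a(x|_B)$. In the same way $x'|_{V_2}=0$.
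\end{proof}

\section{Proofs of Theorems~\ref{th: main} and \ref{th: cok}}

Choose inner edges $e=uv$ and $f=u'v'$ independently and uniformly, and perform the simple switching which replaces them by $uv'$ and $u'v$. Let $M^*$ be the new
adjacency matrix. (If there are no inner edges, put $M^*=M$.) The switching composes $\sigma$ with a random transposition, or does nothing if $e=f$. By
\eqref{eq: uniform}, the pair $(M,M^*)$ is exchangeable. We have
$$
M^*=M-WJW^T,\qquad W=(a\ \,b),\quad a=\ee_u-\ee_{u'},\quad b=\ee_v-\ee_{v'},\quad
J=\begin{pmatrix}0&1\\1&0\end{pmatrix}.
$$
Let $k$ and $k^*$ be the coranks of $M$ and $M^*$ modulo $p$. We start with the argument of \cite{LLTTY2} that switchings reduce a large corank.

\begin{lemma}\label{l: tight}
$\lim_{k_1\to\infty}\limsup_{n\to\infty}\Prob\{k\geq k_1\}=0$.
\end{lemma}

\begin{proof}
We work over $\Fp$. Let $k_1$ be even and suppose that $k\geq k_1$. Let the columns of $Z$ be $k_1$ independent null vectors of $M$. In the directed case take $k_1/2$
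supported on each side. For $\zeta,\zeta'$ in their span,
\begin{equation}\label{eq: linear}
\E_{e,f}\,\chi(\zeta^Ta+\zeta'^Tb)=\big|\E_{uv}\,\chi(\zeta(u)+\zeta'(v))\big|^2.
\end{equation}
By Theorem~\ref{th: deloc} and Fourier inversion, $Z^TW$ is asymptotically uniform, apart from the entries which vanish identically in the directed case. So it has rank two
with conditional probability at least $1-\beta-o(1)$, where $\beta=2p^{1-k_1/2}$.

In that event, $M^*x=0$ implies $Z^TWJW^Tx=0$, hence $W^Tx=0$ and $Mx=0$. Thus $k^*=k-2$. By exchangeability,
\begin{align*}
(1-\beta)\,\Prob\{k\geq k_1+2\}-o(1)&\leq\Prob\{k\geq k_1+2,\ k^*=k-2\}\\
&=\Prob\{k\geq k_1,\ k^*=k+2\}\leq\beta+o(1).
\end{align*}
Since $\beta\to0$ as $k_1\to\infty$, the lemma follows.
\end{proof}

Fix $\Lambda$, and a power $q$ of $p$ such that $(q/p)\Lambda=0$. The cokernel of a matrix over $\Z_p$ is isomorphic to $\Lambda$ if and only if the cokernel of its reduction
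modulo $q$ is. From now on we work over $\Z/q$.

Call a matrix \emph{admissible} if it is symmetric and, in the directed case, its indices are split into two sides of equal size with zero entries within each side. By its
cokernel we mean the cokernel of the block between the sides, which is the whole matrix in the undirected case. Given an admissible $D$, add $2N$ new indices ($N$ on each side
in the directed case) and choose the new entries uniformly subject to admissibility. Let $\Pi_N(D)$ be the probability that the cokernel of the resulting matrix is isomorphic
to $\Lambda$.

If $D'$ is the Schur complement of an invertible principal submatrix of $D$, then
\begin{equation}\label{eq: schur}
\Pi_N(D)=\Pi_N(D').
\end{equation}
Indeed, taking this Schur complement preserves the cokernel and turns a uniform extension of $D$ into a uniform extension of $D'$.

\begin{lemma}\label{l: switch}
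Fix $k_0$, $N$ and $\eta>0$. W.h.p., if $k\leq k_0$, then
$$
\big|\E_{e,f}\,\Pi_N(M^*)-\Pi_{N+1}(M)\big|\leq\eta.
$$
\end{lemma}

\begin{proof}
By Theorem~\ref{th: deloc}, no non-zero null vector of $M$ modulo $p$ vanishes on $Q$. So there is $T\subset Q$ with $|T|=k$ such that restriction to $T$ is a bijection from this
kernel onto $\Fp^T$. Then $M_{T^c,T^c}$ is invertible. Indeed, if $y$ vanishes on $T$ and $My$ is supported on $T$ modulo $p$, then $My$ is orthogonal to the kernel, so $My=0$ and
$y=0$.

Let $G$ be the inverse of $M_{T^c,T^c}$ over $\Z/q$, padded with zeros, and let $M_0$ be the Schur complement, a $k\times k$ matrix. Let $Z$ be the $V\times T$ matrix whose rows in
$T$ form the identity and for which $MZ$ vanishes outside the rows in $T$. Applying \eqref{eq: schur} twice,
$$
\Pi_N(M^*)=\Pi_N\begin{pmatrix}M&W\\W^T&J\end{pmatrix}
=\Pi_N\begin{pmatrix}M_0&Z^TW\\W^TZ&J-W^TGW\end{pmatrix}.
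$$
In the directed case these matrices are admissible, because each column of $Z$ is supported on one side and $G$ vanishes within each side. Since $\Pi_{N+1}(M)=\Pi_{N+1}(M_0)$, it is
enough to prove that $(Z^TW,W^TGW)$ is asymptotically uniform subject to admissibility.

This pair lies in a group of bounded size, so we only have to show that each non-trivial character has mean $o(1)$. Such a character has the form
$$
\chi\big(\zeta^Ta+\zeta'^Tb+\lambda_1a^TGa+\lambda_2a^TGb+\lambda_3b^TGb\big),
$$
where $\zeta,\zeta'$ are in the span of the columns of $Z$ and $(\zeta,\zeta',\lambda_1,\lambda_2,\lambda_3)\neq0$. In the directed case $\lambda_1=\lambda_3=0$, $\zeta$ is supported on
$V_1$, and $\zeta'$ on $V_2$. If all $\lambda_j$ vanish, the mean is given by \eqref{eq: linear}. It is $o(1)$ by Theorem~\ref{th: deloc}, since $M\zeta$ and $M\zeta'$ are supported on
$T$.

Otherwise put $g_w=G\ee_w$ and
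$$
x_f=-2\lambda_1g_{u'}-\lambda_2g_{v'},\qquad x'_f=-\lambda_2g_{u'}-2\lambda_3g_{v'}.
$$
Expanding $a$ and $b$, we see that the character is the product of $\chi(x_f(u)+x'_f(v))$, a function of $e$ of modulus one, and a function of $f$ of modulus one. By the Cauchy--Schwarz
inequality, the squared modulus of its mean is at most
\begin{equation}\label{eq: CS}
\E_{f,f'}\big|\E_{uv}\,\chi\big((x_f-x_{f'})(u)+(x'_f-x'_{f'})(v)\big)\big|.
\end{equation}
For all but a vanishing fraction of pairs, $f$ and $f'$ are distinct and avoid $T$. For $w\notin T$ the vector $Mg_w-\ee_w$ is supported on $T$. Hence the images of $x_f-x_{f'}$ and
$x'_f-x'_{f'}$ under $M$ are supported on a set of at most $k+4$ vertices of $Q$. Since $p$ is odd, at least one of these images is non-zero at $u'$ or $v'$. In the directed case the two
vectors are supported on $V_1$ and $V_2$ respectively. So Theorem~\ref{th: deloc} applies, and \eqref{eq: CS} is $o(1)$.
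\end{proof}

\begin{proof}[Proof of Theorem~\ref{th: cok}]
The matrices $M$ and $M^*$ have the same law. By Lemmas~\ref{l: tight} and \ref{l: switch}, $\E\Pi_N(M)=\E\Pi_{N+1}(M)+o(1)$ for every fixed $N$. Therefore
\begin{equation}\label{eq: iterate}
\Prob\{\Z_p^n/A_n\Z_p^n\cong\Lambda\}=\E\Pi_0(M)=\E\Pi_N(M)+o(1).
\end{equation}

Let $\Pi_\infty$ be the limit stated in the theorem. By \eqref{eq: schur}, $\Pi_N(M)=\Pi_N(M_0)$ for some admissible $k\times k$ matrix $M_0$ which vanishes modulo $p$. Fix such an $M_0$ and
extend it by $2N$ indices. With probability tending to one as $N\to\infty$, the block joining old and new indices contains an invertible $k\times k$ submatrix. Its $2k$ indices then span an
invertible principal submatrix, whose Schur complement is a uniform admissible matrix of order $2N-k$. By \cite{FW} and \cite{CKLPW}, $\Pi_N(M_0)\to\Pi_\infty$ as $N\to\infty$.

There are finitely many $M_0$ of order at most $k_0$. Letting $n\to\infty$ and then $N\to\infty$ in \eqref{eq: iterate}, we obtain
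$$
\limsup_{n\to\infty}\big|\E\Pi_0(M)-\Pi_\infty\big|\leq\limsup_{n\to\infty}\Prob\{k>k_0\}.
$$
The right-hand side tends to zero as $k_0\to\infty$ by Lemma~\ref{l: tight}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th: main}]
If $\Z_p^n/A_n\Z_p^n$ is trivial, then $\det A_n\neq0$. By Theorem~\ref{th: cok} with $\Lambda=0$, for every prime $p\geq p_0$,
$$
\limsup_{n\to\infty}\Prob\{\rk A_n<n\}\leq1-\prod_{i\geq1}(1-p^{-i})\leq\frac1{p-1}.
$$
It remains to let $p\to\infty$.
\end{proof}

\begin{rem}
The argument leaves three questions open. First, condition (ii) does not follow from a spectral gap, so Theorem~\ref{th: main} does not cover all expanders of large girth. We do not know whether
(ii) can be replaced by a lower bound on the girth. Second, the restriction to large primes comes from Lemma~\ref{l: rank}, and we do not know whether Theorem~\ref{th: cok} holds for every prime
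$p>d$. Third, each rewired edge changes the rank by a bounded amount, so the number of rewired edges must be at least proportional to the corank of the initial matrix. It would be interesting to
know whether a constant multiple of the corank, plus any term tending to infinity, is enough.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AGHH} L.~Avena, H.~G\"ulda\c{s}, R.~van der Hofstad, F.~den Hollander,
Mixing times of random walks on dynamic configuration models, Ann. Appl. Probab. 28 (2018).

\bibitem{BS} \'A.~Backhausz, B.~Szegedy,
On large-girth regular graphs and random processes on trees, Random Structures Algorithms 53 (2018).

\bibitem{BLS} C.~Bordenave, M.~Lelarge, J.~Salez,
The rank of diluted random graphs, Ann. Probab. 39 (2011).

\bibitem{Christ} M.~Christ,
The optimal constants in H\"older--Brascamp--Lieb inequalities for discrete Abelian groups, arXiv:1307.8442.

\bibitem{CKLPW} J.~Clancy, N.~Kaplan, T.~Leake, S.~Payne, M.~M.~Wood,
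On a Cohen--Lenstra heuristic for Jacobians of random graphs, J. Algebraic Combin. 42 (2015).

\bibitem{Cook} N.~A.~Cook,
On the singularity of adjacency matrices for random regular digraphs, Probab. Theory Related Fields 167 (2017).

\bibitem{Cook2} N.~A.~Cook,
Lower bounds for the smallest singular value of structured random matrices, Ann. Probab. 46 (2018).

\bibitem{CV} K.~P.~Costello, V.~Vu,
The rank of random graphs, Random Structures Algorithms 33 (2008).

\bibitem{FW} E.~Friedman, L.~C.~Washington,
On the distribution of divisor class groups of curves over a finite field,
in: Th\'eorie des nombres (Qu\'ebec, 1987), de Gruyter, 1989.

\bibitem{GN} Y.~Geng, C.~Nair,
The capacity region of the two-receiver Gaussian vector broadcast channel with private and common messages,
IEEE Trans. Inform. Theory 60 (2014).

\bibitem{HH} Y.~He, J.~Huang,
The oriented Kesten--McKay law for random regular digraphs, arXiv:2609.05297.

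\bibitem{Huang} J.~Huang,
Invertibility of adjacency matrices for random $d$-regular graphs, Duke Math. J. 170 (2021).

\bibitem{KLY} D.~Y.~Kang, J.~Lee, M.~Yu,
Random $p$-adic matrices with fixed zero entries and the Cohen--Lenstra distribution, arXiv:2409.01226.

\bibitem{Kom} J.~Koml\'os,
On the determinant of $(0,1)$ matrices, Studia Sci. Math. Hungar. 2 (1967).

\bibitem{Lei} Y.~Lei,
Singularity of random regular graphs, arXiv:2612.20674.

\bibitem{LLTTY1} A.~E.~Litvak, A.~Lytova, K.~Tikhomirov, N.~Tomczak-Jaegermann, P.~Youssef,
Adjacency matrices of random digraphs: singularity and anti-concentration, J. Math. Anal. Appl. 445 (2017).

\bibitem{LLTTY2} A.~E.~Litvak, A.~Lytova, K.~Tikhomirov, N.~Tomczak-Jaegermann, P.~Youssef,
The rank of random regular digraphs of constant degree, J. Complexity 48 (2018).

\bibitem{Luck} W.~L\"uck,
Approximating $L^2$-invariants by their finite-dimensional analogues, Geom. Funct. Anal. 4 (1994).

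\bibitem{Mes} A.~M\'esz\'aros,
The distribution of sandpile groups of random regular graphs, Trans. Amer. Math. Soc. 373 (2020).

\bibitem{NW} H.~H.~Nguyen, M.~M.~Wood,
Cokernels of adjacency matrices of random $r$-regular graphs, arXiv:1806.10068.

\bibitem{Raj} I.~Rajagopal,
Universality for cokernels of partially random integral matrices, arXiv:2607.06952.

\bibitem{TV} T.~Tao, V.~Vu,
Smooth analysis of the condition number and the least singular value, Math. Comp. 79 (2010).

\bibitem{Wor} N.~C.~Wormald,
Models of random regular graphs, in: Surveys in Combinatorics 1999, Cambridge Univ. Press, 1999.

\end{thebibliography}

\end{document}
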